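# Perfect cloaking with nonsingular materials, and attainable boundary responses of inhomogeneous bodies in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in three dimensions a cavity, or any given inclusion, can be made exactly invisible to all static boundary measurements by a coating whose conductivity tensor is real, symmetric, bounded and uniformly positive. Previous cloaks were either singular or approximate. Consequently the variational constraints used in tomography, even taken all together, cannot certify that a body is homogeneous. More generally, every sufficiently small perturbation of the homogeneous Dirichlet to Neumann map that is controlled by the field in a fixed interior cube is produced exactly by a nonsingular body. The proof replaces a cube obeying a weakly nonlocal law by ordinary material and smaller cubes of the same kind, without changing its response, and then iterates.

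Keywords: cloaking, Dirichlet to Neumann map, variational principles, tomography

## 1 Introduction

Our question is most easily posed through the Dirichlet principle, so we start there. In a body occupying a bounded Lipschitz domain $\Gamma\subset\mathbb R^3$, the electric potential satisfies $\nabla\cdot A\nabla u=0$, where $A(x)$ is a real symmetric measurable conductivity (or permittivity) tensor. We call $A$ *nonsingular* if for some constant $K$

$$K^{-1}I\le A(x)\le KI\quad\text{almost everywhere.}\tag{1.1}$$

We represent boundary data by their harmonic extension $h\in H^1(\Gamma)$. The Dirichlet to Neumann map is then encoded in the quadratic form

$$\Lambda_A(h)=\min_{u-h\in H^1_0(\Gamma)}\int_\Gamma\nabla u\cdot A\nabla u,\tag{1.2}$$

which we call the *response* of the body.

Each trial potential in (1.2), and each trial current in the dual Thompson principle, gives an inequality between the measured response and the unknown tensor. Berryman and Kohn (1990) used these inequalities for tomography. Milton, Seppecher and Bouchitté (2008) extended them to lossy bodies at fixed frequency. Behind such methods lies the question of how much the complete response reveals. It is unchanged when $A$ is replaced by

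$$\Phi_*A=\frac{D\Phi\,A\,D\Phi^T}{|\det D\Phi|}\circ\Phi^{-1},\tag{1.3}$$

where $\Phi$ is a change of variables fixing the boundary. Apart from this, if a body responds exactly like a homogeneous one, can it contain anything?

For smooth coefficients it cannot. This was shown by Sylvester and Uhlmann (1987) for isotropic bodies, and by OpenAI (2026a) for anisotropic ones. In two dimensions it cannot for any nonsingular $A$ (Astala, Lassas and Päivärinta 2005, 2016).

The cloaks of Greenleaf, Lassas and Uhlmann (2003) and Pendry, Schurig and Smith (2006) use a singular $\Phi$ and violate (1.1). Their nonsingular versions are approximate (Kohn, Shen, Vogelius and Weinstein 2008), even when finitely many polarization tensors are made to vanish (Ammari, Kang, Lee and Lim 2013). Recently OpenAI (2026b) constructed two distinct nonsingular scalar conductivities in three dimensions with the same response; see also arXiv:2612.48640 and arXiv:2612.17170. Those results provide indistinguishable pairs, but their statements do not allow the common response to be prescribed. To our knowledge, the existence of a perfect nonsingular cloak has remained open.

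In this paper we construct one.

**Theorem 1.** *Let $\mathcal B\Subset\mathcal B'\Subset\Gamma$ be concentric balls. There is a constant $K$ with the following property. Let $\mathcal B$ be an insulating cavity, a floating perfect conductor, or be filled with any nonsingular conductivity. Then there is a tensor $A$ on $\Gamma\setminus\mathcal B$, satisfying (1.1) and equal to $I$ outside $\mathcal B'$, such that the response of the whole body is exactly $\Lambda_I$.*

In the first two cases a single cloak hides whatever is placed behind the insulating or conducting wall. In the third case the cloak depends on the filling.

**Theorem 2.** *Let $S$ be a compact subset of an open cube $Q\Subset\Gamma$. There are constants $\epsilon_0>0$ and $K$ such that, for every quadratic form $E$ on harmonic functions with*

$$|E(h)|\le\epsilon_0\int_S|\nabla h|^2,\tag{1.4}$$

*there is a tensor $A$, satisfying (1.1) and equal to $I$ outside $Q$, with $\Lambda_A=\Lambda_I+E$.*

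By the Dirichlet and Thompson principles, every nonsingular perturbation supported in $S$ obeys a bound of the form (1.4), with some constant. Theorem 2 is a local converse.

We build on the idea of Camar-Eddine and Seppecher (2002) that networks of thin wires approximate nonlocal laws. Better approximation requires higher contrast, so wires alone do not give (1.1). We therefore stop at a fixed accuracy and cancel the remaining error, which has infinite rank, exactly. Small cubes along the boundary measure the field. Anisotropic cables carry these infinitely many measurements to a few other cubes, each of which applies one block of the required correction. All these cubes obey nonlocal laws of the original kind, so the procedure can be repeated inside them with the same contrast.

## 2 General Theory

We write $\|\cdot\|_S$ for the norm of $L^2(S)$. A *medium* in a domain is a quadratic form $W$ on $H^1$ that is bounded above and below by positive multiples of $\|\nabla u\|^2$. It need not be local. We write $Uh$ for its minimizer with boundary data $h$, and $\Lambda(h)=W(Uh)$ for its response.

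Two elementary facts will be used repeatedly.

* A medium occupying a subdomain may be replaced by any other with the same response. This changes neither the total response nor the minimizers outside that subdomain.
* If $\pi$ is a linear map into a Hilbert space and a quadratic form satisfies $|B(u)|\le\delta\|\pi u\|^2$, then $B(u)=\langle Y\pi u,\pi u\rangle$ with $Y$ symmetric and $\|Y\|\le\delta$.

**Lemma 1.** *Suppose $\|\pi u\|^2\le aW(u)$, and let $Y$ be symmetric with $a\|Y\|\le1/2$. The medium $W(u)+\langle Y\pi u,\pi u\rangle$ has response*

$$\Lambda(h)+\langle Z\pi Uh,\pi Uh\rangle,\qquad Z=Y(1+GY)^{-1},\tag{2.1}$$

*where $0\le G\le a$ depends only on $W$ and $\pi$. Its minimizer $U'h$ satisfies*

$$W(U'h-Uh)^{1/2}\le2a^{1/2}\|Y\|\,\|\pi Uh\|.$$

*Every symmetric $Z$ with $a\|Z\|\le1/3$ is obtained in this way, with $\|Y\|\le\frac32\|Z\|$.*

*Proof.* Let $\pi^*$ be the adjoint of $\pi$ on $(H^1_0,W)$, and let $G=\pi\pi^*$. The Euler–Lagrange equation is $U'h-Uh=-\pi^*Y\pi U'h$. Hence $\pi U'h=(1+GY)^{-1}\pi Uh$, which gives the estimate. Pairing $U'h$ with $Uh$ in the new medium gives (2.1). For the converse take $Y=Z(1-GZ)^{-1}$. ∎

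Now let $\Omega\Subset\Omega'$ be smooth bounded domains with connected boundaries, separated by a collar of unit conductivity. Two fillings of $\Omega'$ are *$\delta$-close* if their responses on $\partial\Omega'$ differ by at most $\delta\|\nabla h\|^2_{\Omega'}$. A medium in $\Omega$ is *Markovian* if its response on $\partial\Omega$ is

$$\tfrac12\iint J(\xi,\xi')\,[h(\xi)-h(\xi')]^2\,d\xi\,d\xi',\qquad0\le J\le C|\xi-\xi'|^{-3},\tag{2.2}$$

with $J$ symmetric and continuous off the diagonal. The next lemma is a version of the construction of Camar-Eddine and Seppecher.

**Lemma 2.** *Let $A_*$ be nonsingular and equal to $I$ outside a compact set $S\subset\Omega$. For each $\delta>0$ there are finitely many smooth positive functions $\sigma$, equal to $1$ outside $\Omega$ and constant near $S$, such that every Markovian medium is $\delta$-close to one of the conductivities $\sigma A_*$.*

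*Proof.* Every response on $\partial\Omega'$ lies between those obtained when $\Omega$ is insulating and when it is perfectly conducting. These two differ by a compact form, because $\Omega\Subset\Omega'$. The responses therefore form a precompact set, on which convergence for each $h$ implies convergence in norm. So it suffices to approximate one Markovian medium, for each fixed $h$.

By monotone convergence we may assume that $J$ is continuous and vanishes near the diagonal. Divide $\partial\Omega$ into regular patches $S_i$ of size $t$. In the middle of each patch place an electrode of comparable size, on which $u$ must take a constant value $u_i$. Replace (2.2) by

$$\sum_{i<j}c_{ij}(u_i-u_j)^2,\qquad c_{ij}=\iint_{S_i\times S_j}J.$$

For potentials of bounded energy in the collar, the step function with values $u_i$ differs from the trace by $O(t^{1/2})$ in $L^2(\partial\Omega)$, by the Poincaré inequality. Conversely, a potential smooth near $\partial\Omega$ can be made constant on the electrodes by a change of size $O(t^{1/2})$ in the $H^1$ norm of the collar. Hence the minima converge as $t\to0$.

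Attach a small perfect conductor to each electrode. Join conductors $i$ and $j$ by a tube whose constant conductivity gives it conductance $c_{ij}$, and let the rest of $\Omega$ be insulating. In three dimensions the tubes can be chosen disjoint, and disjoint from $S$. This realizes the network exactly.

Next give the conductors conductivity $1/\eta$ and the insulator conductivity $\eta A_*$, and let $\eta\to0$. The minima converge, by lower semicontinuity and by using an $H^1$ extension of the limiting minimizer as a trial field. Finally smooth the scalar factor, since responses are continuous under almost everywhere convergence with fixed ellipticity bounds. ∎

**Lemma 3.** *Suppose that $\Omega$ contains $B(x_0,2)$ and a compact set $S$, and that $\|\nabla h\|_S\le Hh(x_0)$ for all positive harmonic functions in $\Omega$. There is an absolute $c>0$ such that the medium $\|\nabla u\|_\Omega^2+B(u)$ is Markovian whenever*

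$$|B(u)|\le\min(1/2,\,cH^{-2})\,\|\nabla u\|_S^2.$$

*Proof.* Let $\Pi_\xi$ be the Poisson kernel. For $B=0$, formula (2.2) holds with $J_0(\xi,\xi')=-\partial_n\Pi_{\xi'}(\xi)$. This is the Douglas formula (Doob 1962).

By the Harnack inequality and the maximum principle, $\Pi_{\xi'}$ is at least $c'\Pi_{\xi'}(x_0)$ times the Green function with pole $x_0$, outside $B(x_0,1)$. Taking normal derivatives gives $J_0\ge c'\Pi_\xi(x_0)\Pi_{\xi'}(x_0)$.

By Lemma 1, $B$ adds to the response a form $E$ that annihilates constants and satisfies $|E(h,h')|\le2cH^{-2}\|\nabla h\|_S\|\nabla h'\|_S$. The new kernel is $J_0-E(\Pi_\xi,\Pi_{\xi'})$, which is nonnegative if $2c\le c'$. ∎

We shall also use the three-ball inequality. If $\Delta v=Vv$ with $V$ bounded, then for three concentric balls of increasing radii

$$\|v\|_{B_2}\le C\|v\|_{B_1}^{\theta}\|v\|_{B_3}^{1-\theta}.\tag{2.3}$$

Here $\theta\in(0,1)$ depends only on the ratios of the radii, and $V$ affects only $C$. This is the standard consequence of the Carleman estimate for the Laplacian; see, for example, Bourgain and Kenig (2005). Through $v=\sigma^{1/2}u$ it applies to $\nabla\cdot\sigma\nabla u=0$ for every smooth positive scalar $\sigma$, with $\theta$ independent of $\sigma$. For harmonic functions it also holds in supremum norms, with $C$ depending only on the ratios of the radii.

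## 3 Cells and their subdivision

Let $p$ be an absolute constant, to be chosen in Lemma 6, and let $n$ be a large multiple of $4$. Put

$$k_m=1+\sqrt m/p\quad(m\ge1),\qquad\epsilon=e^{-n^{1/4}}.$$

The letters $C$ and $c$ denote constants independent of $n$.

For a cube $P$ of side $\ell$, let $d_P$ be the distance to $\partial P$, and let $P^\circ=\{d_P>10\ell/n\}$. A *probe* in $P$ is a sequence $f=(f_m)$ of linear functionals on $H^1(P)$ with

$$|f_m(u)|\le\big\|e^{-k_m\ell/d_P}\nabla u\big\|_P.\tag{3.1}$$

Since $d_P\le\ell/2$, the $\ell^2$ norm satisfies $\|fu\|\le C\|\nabla u\|_P$. A *cell* is a medium $\|\nabla u\|_P^2+B(u)$ such that, for some probe $f$,

$$|B(u)|\le\epsilon\big(\|\nabla u\|^2_{P^\circ}+\|fu\|^2\big).\tag{3.2}$$

These definitions are scale invariant. For large $n$ they imply $|B(u)|\le\frac12\|\nabla u\|_P^2$. Our main task is to prove the following.

**Proposition 4.** *For every sufficiently large $n$ there is a constant $K$ with this property. Every cell has the same response as a medium consisting of finitely many smaller cells, occupying at most half its volume, and of a conductivity satisfying (1.1) in the remainder.*

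Rescale the given cell to $Q=(0,n)^3$ and write $d=d_Q$, so that $Q^\circ=\{d>10\}$. Let $f$ be its probe.

Line $\partial Q$ from the inside with cubes, called *children*. Use cubes of side $4$ at the corners, of side $2$ along the remainder of the edges, and of side $1$ on the remainder of the faces. There are at most $6n^2$ children. They cover $\{d<1\}$ and lie in $\{d<4\}$. The different sizes ensure that each child has on its boundary a *free square*: a unit grid square adjacent to the region not covered by children.

The probes of the children will see only the layer $\mathcal L=\{d<15/16\}$. Although their weights vanish on the faces of the children, together they control harmonic functions. The reason is the following quantitative form of the Levinson log-log theorem (for harmonic versions see Logunov 2014).

**Lemma 5.** *Let $d_{\mathbb Z}$ be the distance to the union of the planes $x_i\in\mathbb Z$. If $h$ is harmonic in $B(x,r)$, with $r\le1$ and $k\ge1$, then*

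$$|\nabla h(x)|\le e^{Ck/r}\big\|e^{-k/d_{\mathbb Z}}\nabla h\big\|_{B(x,r)}.$$

*Proof.* Normalize the norm on the right to be $1$. Put $t(y)=r/2-|y-x|$, and let $\lambda$ be the maximum of $t\log^+|\nabla h|$ on $\{t\ge0\}$. If $\lambda>0$, it is attained at a point $y$ with $t=t(y)>0$.

For small $a$, the ball $B(y,at)$ contains a ball of radius $at/8$ whose distance from the planes is at least $at/8$. On the concentric ball of half that radius, the mean value inequality gives $\log|\nabla h|\le C_ak/t$. On $B(y,4at)$ we have $\log|\nabla h|\le\lambda/((1-4a)t)$. The three-ball inequality, with an absolute $\theta$, therefore gives

$$\lambda\le C+\theta C_ak+\frac{1-\theta}{1-4a}\,\lambda.$$

Taking $a=\theta/8$ yields $\lambda\le Ck$. Now evaluate at $x$. ∎

Let $\omega_k$ equal $e^{-k\ell/d_P}$ on each child $P$, so that $\omega_k\ge e^{-4k/d_{\mathbb Z}}$. For $h$ harmonic in $Q$ and $d(x)\le3/4$, Lemma 5 gives

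$$|\nabla h(x)|\le e^{Ck/d(x)}\|\omega_k\nabla h\|_{B(x,d(x)/4)}.\tag{3.3}$$

The ball in (3.3) lies in $\mathcal L$. Squaring and integrating, we obtain

$$\big\|e^{-Ck/d}\nabla h\big\|_{\{d<1/2\}}\le\|\omega_k\nabla h\|_{\mathcal L}.\tag{3.4}$$

Given probes $f^P$ in the children, define maps into $\ell^2$ by

$$F_ju=\big(e^{-jk_m}f^P_m(u)\big)_{P,m},\qquad j=1,2.$$

They satisfy $\|F_2u\|\le\|F_1u\|\le C\|\nabla u\|_{\mathcal L}$ when the probes depend only on $\nabla u|_{\mathcal L}$.

**Lemma 6.** *If $p$ is a large enough absolute constant and $n$ is large, there are probes $f^P$, depending only on $\nabla u|_{\mathcal L}$, such that for all harmonic $h\in H^1(Q)$*

$$\|\nabla h\|_{\{d>1/2\}}\le Cn^{3/2}\|F_2h\|,\tag{3.5}$$

$$\|fh\|\le C\|\nabla h\|_{Q^\circ}+e^{-n/20}\|F_2h\|.\tag{3.6}$$

*Proof.* Suppose a functional is bounded on harmonic functions by $\|\omega_k\nabla h\|_V$, where $V\subset\mathcal L$. By the Hahn–Banach theorem it agrees on them with a sum of functionals, one for each child $P$ meeting $V$, bounded by $\|\omega_k\nabla u\|_{P\cap V}$.

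For each $m$ we shall split several functionals in this way, with $k=k_{Nm}$. The absolute constant $N$ is chosen so that each child receives at most $N$ pieces. We enter those pieces in its probe at the indices $N(m-1)+1,\dots,Nm$, and set unused entries to zero. Then (3.1) holds.

Cover the surface $\{d=1/2\}$ by balls $B(x,1/50)$ centred on it, with a bounded number of centres in each unit cube. Let $\phi_m(h)$ be the coefficients of $\nabla h$ in the orthonormal basis of gradients of solid harmonics on $B(x,1/8)$, ordered by degree. Then

$$\sup_{B(x,1/50)}|\nabla h|\le C\sum_me^{-\sqrt m}|\phi_m(h)|.$$

By (3.3), the functional $e^{-C_1k_{Nm}}\phi_m$ can be split among a bounded number of children near $x$, where $C_1$ does not depend on $p$. Hence the supremum is at most

$$C\sum_me^{-\sqrt m+(C_1+2)k_{Nm}}\,\|F_2h\|.$$

The sum converges if $p\ge2(C_1+2)\sqrt N$. The maximum principle for $\nabla h$ now gives (3.5).

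Next write $f_m(u)=\int g_m\cdot\nabla u$ with $\|e^{k_mn/d}g_m\|_Q\le1$. The part of this integral over $Q^\circ$ is at most $e^{-2k_m}\|\nabla h\|_{Q^\circ}$. The part over $\{1/2<d<10\}$ is at most $e^{-k_mn/10}\|\nabla h\|_{\{d>1/2\}}$.

Since $k_{Nm}\le\sqrt N\,k_m$, inequality (3.4) bounds the part over $\{d<1/2\}$, for large $n$, by

$$e^{-k_mn}\|\omega_{k_{Nm}}\nabla h\|_{\mathcal L}.$$

Split $e^{k_mn}$ times this last part among all the children. That part is then at most $Cn\,e^{-k_mn+2k_{Nm}}\|F_2h\|$. Summing over $m$ and using (3.5) gives (3.6). ∎

## 4 Links between cells

A *link* consists of a domain $D$, a conductivity $A$ in $D$, and two balls $B^\pm\subset D$ called its *ports*. We describe links at unit scale, where the ports have radius $1$ and centres $x^\pm$. They will be used after rescaling. We write

$$[u]_S^2=\int_S\nabla u\cdot A\nabla u.$$

In a *direct link*, $|x^+-x^-|=4$, the domain $D$ is the ball of radius $R$ about the midpoint, and $A=I$.

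In a *cable*, the ports are far apart, and the construction is as follows.

* Take points $y^\pm$ with $|y^\pm-x^\pm|=4$, such that the balls $B(y^\pm,R)$ are disjoint. Join them by a simple polygonal line, which leaves each of these balls radially, in the direction opposite to $x^\pm$, and does not re-enter it. The domain $D$ is the union of these two balls and a fixed tubular neighbourhood of the line.
* Take smooth domains $T\Subset T'$, separated by a collar. The domain $T$ contains the line and the balls $B(y^\pm,1)$. The domain $T'$ lies in the union of the balls $B(y^\pm,3/2)$ and the $\varrho$-neighbourhood of the line.
* Let $\Phi$ smoothly embed the cylinder $\mathcal Z=\{z_1^2+z_2^2\le1/16,\ |z_3|\le1\}$ in $T$. We require $\Phi$ to be an isometry on each end $\{\pm z_3\ge1/2\}$, taking $(0,0,\pm3/4)$ to $y^\pm$. The rest of its image must avoid the $1/8$-neighbourhoods of the segments $[x^\pm,y^\pm]$.
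* Let $A_*=\Phi_*I$ on $\Phi(\mathcal Z)$ and $A_*=I$ elsewhere. The conductivity of the cable is $A=\sigma A_*$, where $\sigma$ is any smooth positive function equal to $1$ outside $T$.

Unit conductivity in $T$ is Markovian. So by Lemma 2 we may choose $\sigma$ to make the cable $\delta$-close to unit conductivity in $T'$, for any $\delta>0$. The point of the next lemma is that such a cable still transmits infinitely many signals, at an absolute exponential cost.

**Lemma 7.** *There are absolute constants $b\ge1$ and $R$ such that the following holds for a direct link, and for any cable with $\varrho$ small enough, whatever $\sigma$ is. There are linear functionals $c_m,e_m$ and a constant $C_*$, depending on the link, such that*

$$|c_m(u)|\le C_*e^{-\sqrt m}\|\nabla u\|_{B^+},\qquad|e_m(u)|\le C_*e^{-\sqrt m}\|\nabla u\|_{B^-}.\tag{4.1}$$

*If $w_m\in H_0^1(D)$ represents $c_m$ on $H_0^1(D)$ in the energy inner product, then*

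$$e_m(w_j)=e^{-b\sqrt m}\,\delta_{mj}.\tag{4.2}$$

*If $\nabla\cdot A\nabla u=0$ in $D$, then*

$$|c_m(u)|+|e_m(u)|\le C_*e^{-4b\sqrt m}\,[u]_D.\tag{4.3}$$

*Proof.* For $g\in L^2(B^+)^3$, let $w_g\in H^1_0(D)$ represent the functional $\int_{B^+}g\cdot\nabla u$. Then $[w_g]_D\le\|g\|$. Define the compact operator $\mathcal Tg=\nabla w_g|_{B^-}$. Let $\mathcal R^\pm$ take a solution in $D$, with the energy norm, to its gradient on $B^\pm$. We first prove that the singular values satisfy

$$s_m(\mathcal T)\ge C_*^{-1}e^{-b_0\sqrt m},\qquad s_m(\mathcal R^\pm)\le C_*e^{-4b\sqrt m},\tag{4.4}$$

where $b_0$ is absolute and $b=3b_0+2$.

*The lower bound.* Take $g=\nabla H$, where $H$ is a harmonic polynomial of degree at most $q$ vanishing at $x^+$. Let $\chi$ be a cutoff equal to $1$ on $B^+$, with gradient supported in the shell $\Sigma=\{1.2<|x-x^+|<1.4\}$. For any constant $a$,

$$\|g\|^2=\int\nabla w_g\cdot\nabla(\chi H)=\int_\Sigma\nabla\chi\cdot\big(H\nabla w_g-(w_g-a)\nabla H\big).$$

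Hence $\|g\|\le C^q\|w_g-a\|_{H^1(\Sigma)}$.

Let $a$ be the mean of $w_g$ on $B^-$, and propagate smallness from $B^-$ to a neighbourhood of $\Sigma$ by (2.3). For a cable, the chain of balls runs from $x^-$ to $y^-$, then along the axis of $\mathcal Z$ in the coordinates $z$, and then from $y^+$ to $\Sigma$. In each ball the equation has a smooth scalar conductivity. The number of balls and their radii are absolute. The Poincaré inequality and interior estimates therefore give

$$\|w_g-a\|_{H^1(\Sigma)}\le C_*\|\mathcal Tg\|^{\theta}\|g\|^{1-\theta},$$

with $\theta$ absolute. So $\|\mathcal Tg\|\ge C_*^{-1}C^{-q/\theta}\|g\|$ on a space of dimension $(q+1)^2-1$. This proves the first bound in (4.4), with $b_0$ independent of $R\ge7$.

*The upper bound.* Let $u$ be a solution in $D$, and let $h$ be harmonic with the same boundary values. For a cable, let $S$ be the union of the balls $B(y^\pm,5)$ and the $\varrho$-neighbourhood of the line. For a direct link, let $S$ be the ball of radius $5$ about the midpoint. Since $A=I$ outside $S$, the energy estimate gives

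$$\|\nabla u\|_{B^\pm}\le C_*\|\nabla h\|_S,\qquad\|\nabla h\|_D\le C_*[u]_D.$$

We count the linear conditions on $h$ that ensure $\|\nabla h\|_S\le C_*e^{-t}\|\nabla h\|_D$, for $t\ge1$.

For each ball it suffices to remove the solid harmonics of degree up to $1+t/\log(R/5)$.

Cover the neighbourhood of the line by a fixed number of short coaxial cylinders of radius $\varrho$, on which the Taylor series $h=\sum a_{ijk}x_1^ix_2^jx_3^k$ converge geometrically. Here $x_3$ is the axial coordinate. Impose

$$a_{ijk}=0\quad\text{for }j\le1,\ i\le I_1,\ k\le I_1+I_2.$$

Harmonicity then forces $a_{ijk}=0$ whenever $i+j\le I_1$ and $k\le I_2$. The remaining gradient is at most $C_*\big((C'\varrho)^{I_1}+2^{-I_2}\big)\|\nabla h\|_D$, where $C'$ does not depend on $\varrho$ or $\sigma$. So we may take $I_2$ of order $t$, and $I_1$ of order $1+t/\log(1/\varrho)$.

Altogether we need at most $\eta t^2+C_*t$ conditions. Choosing first $R$ large and then $\varrho$ small makes $\eta<(4b)^{-2}$. This proves the second bound in (4.4).

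*The functionals.* Choose unit vectors $g_m\in L^2(B^+)^3$ and $g'_m\in L^2(B^-)^3$ inductively. Require $g_m$ to be orthogonal to the first $m$ left singular vectors of $\mathcal R^+$, and to $\mathcal T^*g_j'$ for $j<m$. Require $g'_m$ to be orthogonal to the first $m$ left singular vectors of $\mathcal R^-$, and to $\mathcal Tg_j$ for $j<m$.

These are at most $2m$ conditions on each vector. So we can arrange

$$\langle g'_m,\mathcal Tg_m\rangle\ge s_{4m+1}(\mathcal T)\ge C_*^{-1}e^{-3b_0\sqrt m}.$$

Multiply both vectors by a common factor, at most $C_*e^{-\sqrt m}$, so that this pairing equals $e^{-b\sqrt m}$. Pairing $\nabla u$ with the resulting vectors defines $c_m$ and $e_m$, and (4.1)–(4.3) follow. ∎

Now let us use links to send the readings of a child $P$. Fix an absolute integer $M\ge(bp)^2$. Take $M$ links with disjoint domains that avoid $\mathcal L$, and with ports $B^+\subset P^\circ$. Let $\kappa=(\kappa_m)$ be the part of $F_1$, or of $F_2$, belonging to $P$.

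Given an integer $m_0$, assign the index $m$ to link number $m$ modulo $M$, and within that link to the index $\nu(m)=m_0+\lceil m/M\rceil$. Denote the corresponding objects of Lemma 7 by $c_{[m]}$, $e_{[m]}$ and $w_{[m]}$. Put

$$\tau=e^{-b\sqrt{m_0+1}},\qquad t_m(u)=\tau e^{b\sqrt{\nu(m)}}\kappa_m(u),\qquad w(u)=\sum_mt_m(u)\,w_{[m]}.$$

The choice of $M$ gives $|t_m|\le e^{k_m}|\kappa_m|\le|f_m^P|$. Define the *emitter*

$$\mathcal E(u)=2\sum_mt_m(u)\,c_{[m]}(u)+[w(u)]^2.$$

It depends only on $u|_P$, and by (4.1)

$$|\mathcal E(u)|\le C_*e^{-\sqrt{m_0}/2}\big(\|\nabla u\|^2_{P^\circ}+\|f^Pu\|^2\big).\tag{4.5}$$

Let $D$ now denote the union of the link domains. Let $W$ be a medium whose bilinear form is $\int\nabla u\cdot A\nabla z$ whenever $z\in H^1_0(D)$. Change variables to $v=u+w(u)$. Since $\kappa$ vanishes on $H_0^1(D)$, this map is a bijection preserving boundary values, and $\kappa v=\kappa u$.

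Write $c_{[m]}(u)=W(w_{[m]},u)+c'_{[m]}(u)$. Then $c'_{[m]}$ vanishes on $H_0^1(D)$. It equals $c_{[m]}$ applied to the solution in $D$ having the boundary values of $u$, so it obeys (4.3). Completing the square gives

$$W(u)+\mathcal E(u)=W(v)+2\tau^3\langle\kappa v,\hat cv\rangle,\qquad\|\hat cv\|\le C_*[v]_D,\tag{4.6}$$

where $\hat c_m=\tau^{-2}e^{b\sqrt{\nu(m)}}c'_{[m]}$.

By (4.2), the sequence $eu=(e_{[m]}(u))$ read at the ports $B^-$ satisfies

$$-eu=\tau\kappa v-ev.\tag{4.7}$$

By (4.3),

$$\|ev\|\le C_*\tau^2[v]_D\quad\text{if }v\text{ is a solution in }D.\tag{4.8}$$

Minimizers of the right side of (4.6) are solutions in $D$. Thus the signal arrives with size $\tau$, its error has size $\tau^2$, and the medium is disturbed only at order $\tau^3$. For several emitters with disjoint link domains, (4.6)–(4.8) hold with direct sums.

## 5 The replacement of a cell by smaller cells

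We now prove Proposition 4, beginning with the layout.

**The layout.** On one half of each free square place $M$ direct links of scale $\gamma$. Their midpoints lie on the square, and their ports $B^+$ lie inside the child. The absolute constant $\gamma$ is chosen so small that their domains are disjoint, avoid the edges of the square, and have radius less than $1/20$. For large $n$, the ports $B^+$ lie in $P^\circ$.

Let $\rho(x)$ be the distance to the union of the children. Choose a smooth *core* $\Omega$, with a collar, such that

$$\{x\in Q:\rho>\gamma/2\}\subset\Omega\Subset\Omega'\subset\{x\in Q:\rho>\gamma/4\}.$$

Let $S$ be the closure of the union of $Q^\circ$ and the ports $B^-$ of the direct links. Each point of $S$ can be joined to the centre $x_0$ of $Q$ by a Harnack chain of $O(\log n)$ balls in $\Omega$. So Lemma 3 applies with $H=n^C$.

Cables have scale $40/n$. At each end, the free square lies midway between $x^\pm$ and $y^\pm$, so the port lies in $P^\circ$ and $T'$ avoids the children. The other half of each free square has room for $cn^2$ such ends.

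Divide the children into $L\ge2$ groups of nearly equal size. For each pair of groups, designate a different child as a *processor*. Run $M$ cables to it from every child in those two groups. A processor receives at most $2M(6n^2/L+1)$ cables, and a child emits $(L-1)M$. With $L$ a large absolute constant, there is room for all of them once $n$ is large.

Route the cables through the connected gap $\{0<\rho<\gamma/4\}$. In three dimensions their domains can be made disjoint from one another, from the direct links and from $\Omega'$. All link domains avoid $\mathcal L$ and $Q^\circ$.

Put $\tau=e^{-b\sqrt{n+1}}$, and choose each cable $\tau^3$-close to unit conductivity. This fixes a conductivity $A_0$, equal to $I$ outside the cables, which does not depend on the given cell. Let $W_0(u)=[u]_Q^2$ be its energy. Below, $\Lambda_j$ and $U_j$ denote the response and minimizer of $W_j$.

**The first correction.** Write $X\lesssim X'$ for $X\le n^CX'$, and put

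$$\mathcal N(h)=\|F_2h\|,\qquad\mathcal M(h)^2=\|\nabla h\|^2_{Q^\circ}+\tau^2\mathcal N(h)^2.$$

Let $\Lambda$ be the response of the given cell. By Lemma 1, (3.2) and (3.6), and because $e^{-n/20}\le\tau$,

$$\big|\Lambda(h)-\|\nabla h\|_Q^2\big|\le C\epsilon\,\mathcal M(h)^2.\tag{5.1}$$

Seen from outside the sets $T'$, the cables perturb the homogeneous medium by a form bounded by $\tau^3\|\nabla u\|^2_{\cup T'}$. So Lemma 1 and (3.5) give

$$\big|\Lambda_0(h)-\|\nabla h\|_Q^2\big|\lesssim\tau^3\mathcal N^2,\qquad\|\nabla(U_0h-h)\|_{Q\setminus\cup T'}\lesssim\tau^3\mathcal N,\qquad[U_0h]_{\{d>1/2\}}\lesssim\mathcal N.\tag{5.2}$$

Add emitters $\mathcal E_1$ that send $F_2$ through the direct links, with $m_0=n$. For direct links $C_*$ is absolute. In the variable $v$, the medium becomes

$$W_1(v)=W_0(v)+2\tau^3\langle F_2v,\hat cv\rangle.$$

Lemma 1, applied with $\pi=(F_2,\hat c)$, gives

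$$\big|\Lambda_1(h)-\|\nabla h\|_Q^2\big|\lesssim\tau^3\mathcal N^2,\qquad[U_1h-U_0h]_Q\lesssim\tau^3\mathcal N.\tag{5.3}$$

The core has access to the quantities $(\nabla u|_{Q^\circ},-eu)$. By (4.7), these equal

$$\pi_1v=(\nabla v|_{Q^\circ},\ \tau F_2v-ev).$$

By (4.8), (5.2) and (5.3), the vector $\pi_1U_1h$ differs from $(\nabla h|_{Q^\circ},\tau F_2h)$ by at most $n^C\tau^2\mathcal N$. Since $n^C\tau\le\epsilon$ for large $n$, we conclude that

$$\|\pi_1U_1h\|\ge\tfrac12\mathcal M(h),\qquad|\Lambda(h)-\Lambda_1(h)|\le C\epsilon\,\|\pi_1U_1h\|^2.$$

The converse part of Lemma 1 now provides a form $B_\Omega$, with $|B_\Omega(u)|\le C\epsilon\|\nabla u\|_S^2$, such that

$$W_2=W_0+\mathcal E_1+B_\Omega$$

has response exactly $\Lambda$. Because $\epsilon n^C\to0$, Lemma 3 shows that the *ideal core* $\|\nabla u\|^2_\Omega+B_\Omega(u)$ is Markovian.

In the variable $v$, adding $B_\Omega$ changes the minimizer by at most $C\epsilon\mathcal M\lesssim\epsilon\mathcal N$ in energy norm. Returning to the variable $u$ leaves $F_1$ unchanged. It adds a field of energy norm at most $C\|F_1v\|$, since $|t_m|\le e^{k_m}|\kappa_m|$ and $\kappa=F_2$. As $\mathcal N\le\|F_1h\|$, it follows that for large $n$

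$$\|F_1(U_2h-h)\|\le\tfrac14\|F_1h\|,\qquad[U_2h]_{\{d>1/2\}}\lesssim\|F_1h\|.\tag{5.4}$$

We now fix $n$. From here on, $C_*$ may depend on $n$ and on the cables, but not on the given cell or on the parameter $\tau_2$ introduced next.

**The second correction.** Add emitters $\mathcal E_2$ that send $F_1$ through the cables, using a new large value of $m_0$. Call the corresponding small parameter $\tau_2$. The transmitted sequence is $\mathcal DF_1$, where $\mathcal D$ copies the readings of each group to each of its $L-1$ processors.

Consider any filling of $\Omega'$ that is $\tau_2^3$-close to the ideal core. Installing it has the same effect, outside $\Omega'$, as adding to $W_2$ a form $B'$ with

$$|B'(u)|\le\tau_2^3\|\nabla u\|^2_{\Omega'}.$$

Indeed, we take $B'$ to be the difference of the two responses, evaluated on $u|_{\partial\Omega'}$.

The forms $\mathcal E_1$, $B_\Omega$ and $B'$ vanish when one argument is supported in the cable domains, so (4.6) applies. In the new variable $v$ the medium is

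$$W_3(v)=W_2(v)+B'(v)+2\tau_2^3\langle\mathcal DF_1v,\hat cv\rangle.$$

Put $\phi(h)=F_1U_3h$. For small $\tau_2$, Lemma 1, (5.4) and (4.8) give

$$\|\phi(h)\|\ge\tfrac12\|F_1h\|,\qquad|\Lambda(h)-\Lambda_3(h)|\le C_*\tau_2^3\|\phi(h)\|^2,\qquad\|eU_3h\|\le C_*\tau_2^2\|\phi(h)\|.$$

The processors read $\pi_2v=\tau_2\mathcal DF_1v-ev$. Hence there are operators $Z=Z^*$ and $X$, both of norm at most $C_*\tau_2$, such that

$$\Lambda-\Lambda_3=\tau_2^2\langle Z\phi,\phi\rangle,\qquad\pi_2U_3h=\tau_2(\mathcal D+X)\phi(h).$$

We add the form $\langle Y\pi_2v,\pi_2v\rangle$, where $Y$ is symmetric and block diagonal, with one block for each processor. In the variable $u$, each block involves only the field in the ports of that processor. By (2.1), the response is exactly $\Lambda$ provided that

$$(\mathcal D+X)^*\,Y(1+GY)^{-1}(\mathcal D+X)=Z,\tag{5.5}$$

where $\|G\|\le C_*$.

The linear map $Y\mapsto\mathcal D^*Y\mathcal D$ has a bounded right inverse. To construct it, write a symmetric operator in blocks indexed by the groups. Give its $(i,j)$ and $(j,i)$ blocks to the processor of groups $i$ and $j$. Share its $(i,i)$ block equally among the processors of group $i$.

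The rest of the left side of (5.5) vanishes at $Y=0$, and has Lipschitz constant at most $C_*(\|X\|+\|Y\|)$. For small $\tau_2$, the contraction principle therefore solves (5.5), with $\|Y\|\le C_*\tau_2$.

**Conclusion.** Each child now carries its share of $\mathcal E_1$, its share of $\mathcal E_2$, and possibly a processor form. By (4.5), the first satisfies (3.2) with $\epsilon/3$ in place of $\epsilon$, since $Ce^{-\sqrt n/2}\le\epsilon/3$. The other two do so once $\tau_2$ is small enough. We fix such a $\tau_2$, independently of the given cell. Every child is then a cell, and the children occupy a volume fraction at most $24/n\le1/2$.

Finally, by Lemma 2 with $A_*=I$, choose a scalar conductivity that is $\frac12\tau_2^3$-close to the ideal core, and use it as the filling of $\Omega'$. It is taken from a finite list that does not depend on the given cell. The cables are also fixed. Hence all the material outside the children satisfies (1.1) with a single constant $K$. This proves Proposition 4. ∎

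## 6 Application to Cloaking and Tomography

Apply Proposition 4 to a cell, then to each of its children, and so on. After $j$ steps we have a medium $W^{(j)}$ with the original response. Its cells occupy a decreasing sequence of sets $S_j$, of volume fraction at most $2^{-j}$. Material outside $S_j$ is never altered again. This defines almost everywhere a tensor $A$ satisfying (1.1).

The media $W^{(j)}$ are uniformly coercive. If $W$ is the energy associated with $A$, then

$$|W^{(j)}(u,z)-W(u,z)|\le C(K)\,\|\nabla u\|_{S_j}\|\nabla z\|_{S_j}.$$

Take $u$ to be the minimizer for $W$ with given boundary data. Since $\|\nabla u\|_{S_j}\to0$, the minimizers for $W^{(j)}$ converge to $u$ in $H^1$, and their energies converge to $W(u)$. Therefore *every cell has exactly the response of a conductivity satisfying* (1.1).

*Proof of Theorem 2.* Choose $n$ so large that $S\subset Q^\circ$, and let $\epsilon_0=\epsilon/2$. Apply Lemma 1 in $\Gamma$, with $\pi u=\nabla u|_S$. It shows that $\Lambda_I+E$ is the response of a medium $\|\nabla u\|_\Gamma^2+B(u)$ with $|B(u)|\le\epsilon\|\nabla u\|_S^2$. The part of this medium in $Q$ is a cell, with zero probe. Replace it by a nonsingular conductivity with the same response. ∎

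*Proof of Theorem 1.* Take a cube $Q\Subset\mathcal B$, and apply the construction of Section 5 to the homogeneous cell, for which $B=0$. The scalar core equals $1$ in the collar $\Omega'\setminus\overline\Omega$. Choose a small ball $\mathcal B_0$ in that collar.

As the radius of $\mathcal B_0$ tends to zero, the responses on $\partial\Omega'$ obtained by making it insulating or perfectly conducting both converge to the unperturbed response. The convergence is in norm, by the compactness argument in Lemma 2. By the Dirichlet principle, any other filling of $\mathcal B_0$ gives a response between these two. So we can fix $\mathcal B_0$ such that the core is $\tau_2^3$-close to the ideal core, whatever $\mathcal B_0$ contains.

The second correction applies to every such core. Carry it out, and replace all the children by nonsingular conductivities. We obtain a body with response $\Lambda_I$ that contains the prescribed filling in $\mathcal B_0$. Its ellipticity bounds outside $\mathcal B_0$ do not depend on that filling.

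Finally, choose a diffeomorphism $\Phi$ that equals the identity outside $\mathcal B'$ and maps $\mathcal B_0$ onto $\mathcal B$. Take as the filling of $\mathcal B_0$ the pullback of the given filling of $\mathcal B$, and apply (1.3). ∎

For tomography, Theorem 1 means that no inequality derived from the response, by any choice of trial fields, can distinguish the homogeneous body from a nonsingular one containing a large cavity. This ambiguity is not a change of variables, since the two conducting regions have different topology. Some further information, such as regularity or a restriction on the contrast, is indispensable.

Theorem 2 allows the polarization tensors of all orders to be prescribed together. Take

$$E(h)=\sum_{|\alpha|,|\beta|\ge1}M_{\alpha\beta}\,\frac{\partial^\alpha h(x_0)}{\alpha!}\,\frac{\partial^\beta h(x_0)}{\beta!},$$

where $M_{\alpha\beta}$ is any real symmetric array with $|M_{\alpha\beta}|\le r^{|\alpha|+|\beta|}$. If $r$ is small enough, interior estimates give (1.4), so $E$ is realized exactly. For example, there are nonsingular inclusions that scatter every applied field as a pure dipole.

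The cloaks constructed here are anisotropic, have structure at arbitrarily small scales, and have a very large contrast $K$. Anisotropy is used in the cables and in the final change of variables. We have not shown that a scalar conductivity can do the same, nor have we treated the wave equations at nonzero frequency.
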